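\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\newcommand{\lsim}{\lesssim}
\newcommand{\Lip}{\textup{Lip}}
\newcommand{\Id}{\textup{Id}}
\newcommand{\dist}{\textup{dist}}

\title{Quantitative nullhomotopy with linear thickness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ and $Y$ be finite complexes with $Y$ simply connected. We show that every null-homotopic $L$-Lipschitz map $X \rightarrow Y$ can be contracted through $O(L)$-Lipschitz maps, by a homotopy whose length is polynomial in $L$. This answers a question of Gromov. A linear bound was known for targets with positive weights, and the general bound was $O(L^2)$. The same estimate holds in every fixed homotopy class.
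\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The \emph{thickness} of a homotopy $F: X \times [0,1] \rightarrow Y$ is the supremum of the Lipschitz constants of the maps $F(\cdot,t)$. Its \emph{length} is the supremum of the Lipschitz constants of the paths $F(x,\cdot)$. Suppose that $X$ and $Y$ are finite complexes and $Y$ is simply connected. Gromov \cite{Gr} asked how thick a homotopy between two $L$-Lipschitz maps has to be, and in particular whether thickness $O(L)$ is enough. The most studied case is that of null-homotopies.

Linear thickness is known under restrictions on the rational homotopy type of $Y$. Ferry-Weinberger \cite{FW} treated targets with finite homotopy groups, and Chambers-Dotterrer-Manin-Weinberger \cite{CDMW} treated rational products of Eilenberg-MacLane spaces. For null-homotopies, Chambers-Manin-Weinberger \cite{CMW} added spheres and homogeneous spaces. Manin \cite{M} added all spaces with positive weights, meaning that the minimal model has a family of automorphisms which contracts it to zero.

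Two stronger forms of the question have negative answers. Thickness and length of a null-homotopy can both be made linear for the scalable spaces of Berdnikov-Manin \cite{BM}, but Berdnikov-Guth-Manin \cite{BGM} showed that this fails in general. Block-Manin-Weinberger \cite{BMW} found sequences of pairs of homotopic maps which cannot be joined with linear thickness.

Our main result gives linear thickness for every simply connected target and every homotopy class.

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be finite simplicial complexes with $Y$ simply connected, and let $f_0: X \rightarrow Y$ be Lipschitz. There is a constant $C = C(X,Y,f_0)$ with the following property. For every $L \ge 1$, every $L$-Lipschitz map homotopic to $f_0$ is joined to $f_0$ by a homotopy of thickness at most $CL$ and length at most $CL^C$.
\end{theorem}

Taking $f_0$ constant settles the question for null-homotopies. The theorem applies to compact Riemannian manifolds, since they have bi-Lipschitz triangulations. The examples of \cite{BMW} show that the dependence of $C$ on $f_0$ cannot be removed. We do not determine the best exponent for the length.

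To our knowledge, the best earlier result for a general target is the following theorem of Manin \cite{M}, which is an input to our proof.

\begin{theorem}\label{thm:manin}
For $X$ and $Y$ as above there are constants $C$ and $k$ so that any two homotopic $L$-Lipschitz maps $X \rightarrow Y$ are joined by a $C(L+1)^k$-Lipschitz homotopy. If one of the maps is constant, one can take $k = 2$.
\end{theorem}

For a target with positive weights, one contracts the pulled-back differential forms using the automorphisms of the model. A general target has no such automorphisms. Its Halperin-Stasheff model does have a grading which the differential respects up to terms of lower weight. We contract using this grading and then correct the error. The corrections are unbounded as $L \rightarrow \infty$, but at each scale they are a definite power smaller than what a Lipschitz map can carry at that scale. This lets us confine them to thin neighborhoods of a hierarchy of grids. Our second result makes room for them there.

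By the \emph{grid of mesh $K$} in $\RR^N$ we mean the set of points with at least one coordinate in $K\ZZ$.

\begin{theorem}\label{thm:construction}
For each $N \ge 2$ there are $\gamma > 0$ and $K_0$ so that the following holds. For $K \ge K_0$ there is a smooth $(1+K^{-\gamma})$-Lipschitz map $\psi: \RR^N \rightarrow \RR^N$ which moves points by at most $K$, and which satisfies $\|d\psi_x\| \le K^{-\gamma}$ whenever $\psi(x)$ is within distance $1$ of the grid of mesh $K$.
\end{theorem}

The losses $K^{-\gamma}$ are summable over our scales, which is why the final thickness is linear and not just $L^{1+\epsilon}$. When the domain is a sphere, the constant does not depend on the homotopy class.

\begin{corollary}\label{cor:spheres}
Let $Y$ be a finite simply connected complex. For $L \ge 1$, any two homotopic $L$-Lipschitz maps $S^n \rightarrow Y$ are homotopic through $C(n,Y)L$-Lipschitz maps.
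\end{corollary}

\subsection*{Sources of the method}
Our starting point was the work of Kumanduri \cite{K} on null-homotopies of small $k$-dilation. He shows that the Hopf invariant survives when forms are only almost closed. Following Guth \cite{Gu}, he also builds null-homotopies by enlarging the thin set on which a map behaves badly. Lemma \ref{lem:correction} and Theorem \ref{thm:construction} play these two roles for the Lipschitz constant. The proof of the latter combines a corrugation, as in the Nash-Kuiper theorem, with a function modeled on the width functions of \cite{ACP}. Contracting by a grading is the method of \cite{CMW} and \cite{M}. The weights we use appear for formal spaces in \cite{BM}, and the self-maps in Lemma \ref{lem:formal} are a crude version of those in \cite{BGM}.

\section{Preliminaries}\label{sec:background}

\subsection{Flat forms}

For a polyhedron or an open subset $Z$ of Euclidean space, $\Omega^\ast(Z)$ denotes the algebra of flat forms. These are the bounded measurable forms with bounded differential; see \cite{W} and \cite{BM}. They include the piecewise polynomial forms, and both kinds of forms compute the real cohomology of a finite simplicial pair. Flat forms pull back under Lipschitz maps, and they can be restricted to subpolyhedra and glued along them.

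Pointwise inequalities are meant almost everywhere. If $\omega$ is a $k$-form with $|\omega| \le b$ near $g(x)$, and $g$ is $\ell$-Lipschitz near $x$, then $|g^\ast\omega| \le \ell^k b$ near $x$. If $k \ge 2$ and $g$ factors through an interval, then $g^\ast \omega = 0$.

We regard forms on $Z$ as forms on $Z \times [0,T]$. For a form $\omega$ on this product, write $\omega|_\tau$ for its restriction to $Z \times \{\tau\}$ and $I\omega = \int_0^\tau \iota_{\partial_\tau}\omega$ for its fiberwise primitive. Then
\begin{equation}\label{eq:poincare}
dI\omega + Id\omega = \omega - \omega|_0.
\end{equation}

\begin{prop}[Co-isoperimetric inequality \cite{Gr2, M, BM}]\label{prop:coiso}
Let $(Z,A)$ be a finite simplicial pair. If $\omega \in \Omega^\ast(Z)$ has a primitive vanishing on $A$, then it has such a primitive $\zeta$ with $\|\zeta\|_{L^\infty} \le C(Z,A)\|\omega\|_{L^\infty}$.
\end{prop}

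\subsection{The filtered model}

Fix a finite simply connected simplicial complex $Y$. We recall the construction of Halperin-Stasheff \cite{HS}. The minimal model $(\Lambda V,d_0)$ of the algebra $H^\ast(Y;\QQ)$ has a second grading by non-negative integers, which we call \emph{depth}. The differential $d_0$ lowers depth by one, and its cohomology lies in depth zero. The space $V$ is finite dimensional in each degree and vanishes in degrees less than $2$. Moreover, there is a differential
\[ D = d_0 + d_1 + d_2 + \cdots \]
on $\Lambda V$, where $d_i$ lowers depth by $i+1$, and there is a quasi-isomorphism $m$ from $(\Lambda V, D)$ to the rational piecewise polynomial forms on $Y$.

Fix a basis of $V$ which is homogeneous for both gradings, and call its elements \emph{generators}. A generator $v$ has a degree $|v| \ge 2$, a depth $a = a(v)$, and a \emph{weight}
\[ w = w(v) = |v| + a(v). \]
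The derivation $d_i$ lowers weight by $i$. On a space of given dimension only finitely many generators can be sent to nonzero forms, and our estimates always refer to these.

For $0 \le s \le 1$ let $D_s = \sum_i s^i d_i$. This is again a differential, with $D_1 = D$ and $D_0 = d_0$. A \emph{$D_s$-map on $Z$} is a homomorphism of differential graded algebras $\varphi: (\Lambda V,D_s) \rightarrow \Omega^\ast(Z)$. For example, a Lipschitz map $f: Z \rightarrow Y$ gives the $D$-map $f^\ast m$. Put
\[ (S_t\varphi)(v) = t^{w(v)}\varphi(v). \]
The operation $S_t$ takes $D_0$-maps to $D_0$-maps, and for $t \le 1$ it takes $D$-maps to $D_t$-maps.

A \emph{homotopy} of homomorphisms is a homomorphism into $\Omega^\ast(Z \times [0,T])$. It is \emph{relative to $A$} if its restriction to $A \times [0,T]$ is pulled back from $A$. We pass from forms back to maps with the following theorem; see \cite{BM} for its formulation with flat forms.

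\begin{theorem}[Shadowing principle {\cite[Theorem 4.1]{M}}]\label{thm:shadow}
Let $\mu: \mathcal{M} \rightarrow \Omega^\ast(W)$ be a minimal model of a finite simply connected complex $W$. For all $n$ and $b$ there is a constant $C$ with the following property. Let $(Z,A)$ be a finite $n$-dimensional simplicial pair with unit equilateral simplices, and let $F: Z \rightarrow W$ be a Lipschitz map which is $b$-Lipschitz on $A$. Suppose that $\varphi: \mathcal{M} \rightarrow \Omega^\ast(Z)$ is homotopic to $F^\ast\mu$ relative to $A$ and has norm at most $b$ on generators. Then $F$ is homotopic relative to $A$ to a $C$-Lipschitz map $g$. Moreover, $\varphi$ is joined to $g^\ast\mu$ by a homotopy on $Z \times [0,1]$ which has norm at most $C$ on generators.
\end{theorem}

The constant is independent of $Z$. We apply the theorem to large cubes and to rescaled copies of a fixed complex times an interval. By edgewise subdivision \cite{EG}, these have triangulations whose simplices are uniformly bi-Lipschitz to unit equilateral ones.

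\subsection{Two lemmas on homotopies}

The first lemma corrects an approximate homotopy to an exact one.

\begin{lemma}\label{lem:correction}
Let $\varphi$ be a $D_s$-map on $Z$. Let $\Theta: \Lambda V \rightarrow \Omega^\ast(Z \times [0,T])$ be a homomorphism of graded algebras, which need not commute with differentials. Define $\widetilde\Theta$ by induction on depth using the formula
\begin{equation}\label{eq:correction}
\widetilde\Theta(v) = \Theta(v) + \bigl(\varphi(v) - \Theta(v)|_0\bigr) + I\bigl(\widetilde\Theta(D_sv) - d\Theta(v)\bigr).
\end{equation}
\begin{enumerate}
\item $\widetilde\Theta$ is a homotopy of $D_s$-maps starting at $\varphi$. It equals $\Theta$ if $\Theta$ is already such a homotopy, and it is constant if $\Theta$ vanishes on $V$. The construction commutes with restriction in $Z$ and is polynomial in the forms $\Theta(v)$.
\item Let $r \ge \max(1,T)$ and $0 \le \theta \le 1 \le M$. Suppose that for all generators
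\begin{gather*}
|\Theta(v)| \le Mr^{a}, \qquad |d\Theta(v) - \Theta(D_sv)| \le M\theta r^{a-1}, \\
\bigl|\varphi(v) - \Theta(v)|_0\bigr| \le M\theta r^{a}.
\end{gather*}
Then $|\widetilde\Theta(v) - \Theta(v)| \le CM^C\theta r^{a}$, where $C$ depends only on $Y$ and $\dim Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction the form $\widetilde\Theta(D_sv) - d\Theta(v)$ is closed, and at time $0$ it restricts to $d(\varphi(v) - \Theta(v)|_0)$. So (\ref{eq:poincare}) gives $d\widetilde\Theta(v) = \widetilde\Theta(D_sv)$. The rest of (1) follows from the formula by induction.

Each monomial of $D_sv$ has a bounded number of factors, of total depth at most $a-1$. If the estimate in (2) holds in lower depth, we therefore have $|\widetilde\Theta(D_sv) - \Theta(D_sv)| \le CM^C\theta r^{a-1}$. The integrand in (\ref{eq:correction}) obeys a bound of the same form, and it is integrated over an interval of length at most $r$.
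\end{proof}

The second lemma puts $D$-maps into normal forms. It is a quantitative version of the usual lifting lemma, as in \cite{M}.

\begin{lemma}\label{lem:normal}
Let $(Z,A)$ be a finite simplicial pair, let $L \ge 1$, and let $\varphi$ be a $D$-map on $Z$ with $|\varphi(v)| \le L^{w}$. In each of the following cases there is a homotopy $\Phi$ on $Z \times [0,1]$, relative to $A$ and with $|\Phi(v)| \le CL^w$, from $\varphi$ to a $D$-map $p$ of the stated form.
\begin{enumerate}
\item If the forms $\varphi(v)|_A$ are polynomial of degree at most $e$ on each simplex, then the forms $p(v)$ are polynomial of degree at most $C$ on each simplex.
\item If $(Z,A) = (X \times [0,1], X \times \{0,1\})$, with interval coordinate $\sigma$, and $\varphi$ restricts to $p_0$ at both ends, then $p(v) = p_0(v) + d\sigma \wedge \alpha(v)$ with $\alpha(v) \in \Omega^\ast(X)$.
\end{enumerate}
The constant $C$ depends only on $Y$, $(Z,A)$ and $e$.
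\end{lemma}

\begin{proof}
Suppose that $\Phi$ and $p$ are defined in depth less than $a(v)$, and put $\omega = \varphi(v) + I\Phi(Dv)|_1$. Then $d\omega = p(Dv)$ and $\omega|_A = \varphi(v)|_A$. Since $D$ does not raise weight, $\omega$ and $d\omega$ are $O(L^w)$. It suffices to write
\[ \omega = p(v) + d\zeta, \qquad \zeta|_A = 0, \]
with $p(v)$ of the stated form and with $p(v)$ and $\zeta$ both $O(L^w)$. We can then set $\Phi(v) = \varphi(v) + I\Phi(Dv) - d(\tau\zeta)$.

In case (1), consider all forms whose differential and whose restriction to $A$ are polynomial of a given bounded degree, modulo differentials of forms vanishing on $A$. The class of a form is determined by its differential, its restriction to $A$, and its integrals over the simplices. So the quotient is finite dimensional and the quotient map is bounded. Every class contains a polynomial form, because polynomial forms extend from $A$ and compute $H^\ast(Z,A)$. A linear choice of polynomial representatives gives $p(v)$, and Proposition \ref{prop:coiso} gives $\zeta$.

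In case (2), we have $d\omega = p_0(Dv) + d\sigma \wedge \nu$ for some $\nu \in \Omega^\ast(X)$. Let $I_\sigma$ be the fiberwise primitive in $\sigma$, and put $\alpha(v) = I_\sigma\omega|_1$ and $\zeta = I_\sigma\omega - \sigma\alpha(v)$. By (\ref{eq:poincare}), $dI_\sigma\omega = \omega - p_0(v) - \sigma\nu$. Hence $d\alpha(v) = -\nu$ and $d\zeta = \omega - p_0(v) - d\sigma \wedge \alpha(v)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main_proof}

We deduce Theorem \ref{thm:main} from Theorem \ref{thm:construction} and the following result, whose proof is in Section \ref{sec:realization}. It says that a form of depth $a$ and size $\rho^a$ can be traded for much smaller forms, provided that we have a region of width $\rho$ to work in.

\begin{theorem}\label{thm:realization}
For all $N \ge 2$, $b \ge 1$ and $\epsilon > 0$ there is a constant $C$, depending also on $Y$, with the following property. Let $\rho: \RR^N \rightarrow [1,R]$ be $2$-Lipschitz, and let $\varphi$ be a $D$-map on an open set $U \subset \RR^N$ with $|\varphi(v)| \le b\rho^{a}$. Then on the set of points farther than $CR$ from $\RR^N \setminus U$ there is a $D$-map $\varphi'$ which satisfies $|\varphi'(v)| \le C\rho^\epsilon$ and agrees with $\varphi$ where $\rho < 2$.
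\end{theorem}

We also need to follow the contraction $S_t$ approximately without leaving a homotopy class. This will be reduced to a statement in finite dimensions.

\begin{lemma}\label{lem:path}
Let $E: \mathcal{B} \rightarrow \mathcal{P}$ be a polynomial map between Euclidean spaces. Let $S_t$ act on $\mathcal{P}$ by multiplying each coordinate by a positive integer power of $t$. Fix positive integers $e$ and $b$. There are $c \in (0,1]$ and $C$ so that the following holds for all large $L$. If
\begin{equation}\label{eq:admissible}
|\beta| \le L^e \quad \text{and} \quad |S_{1/L}E(\beta)| \le b,
\end{equation}
then there is an $L^C$-Lipschitz path $\sigma \mapsto (t(\sigma),\beta(\sigma))$ in $[0,1] \times \mathcal{B}$, defined on $[0,1]$ and running from $(1,\beta)$ to $(0,0)$, with
\[ \bigl|S_{1/L}\bigl(E(\beta(\sigma)) - S_{t(\sigma)}E(\beta)\bigr)\bigr| \le L^{-c}. \]
\end{lemma}

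\begin{proof}
We use standard facts about semialgebraic sets \cite{BCR}. Let $\Sigma(\beta,L,\delta)$ be the set of pairs $(t,\beta')$ with
\[ 0 \le t \le 1, \qquad |\beta'| \le L^e, \qquad \bigl|S_{1/L}\bigl(E(\beta') - S_tE(\beta)\bigr)\bigr| \le \delta. \]
Let $\delta(L)$ be the infimum of those $\delta$ such that, for every $\beta$ satisfying (\ref{eq:admissible}), the points $(1,\beta)$ and $(0,0)$ are joined by a path in $\Sigma(\beta,L,\delta)$. By Hardt's triviality theorem, lying in the same component of a member of a semialgebraic family is a semialgebraic condition. So $\delta(L)$ is a semialgebraic function.

We claim that $\delta(L) \rightarrow 0$. If not, there is $\delta_0 > 0$ with $\delta(L) > \delta_0$ for all large $L$. Choose $\beta_L$ semialgebraically in $L$, satisfying (\ref{eq:admissible}), so that the two points are not joined in $\Sigma(\beta_L,L,\delta_0)$. The curve $\beta_L$ is continuous on some ray $[L_0,\infty)$, and the bounded semialgebraic curve $z(L) = S_{1/L}E(\beta_L)$ converges. Along the path $t \mapsto (t,\beta_{tL})$, for $L_0/L \le t \le 1$, we have
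\[ \bigl|S_{1/L}\bigl(E(\beta_{tL}) - S_tE(\beta_L)\bigr)\bigr| = |S_t(z(tL) - z(L))| \le t\,|z(tL) - z(L)|. \]
This tends to zero uniformly in $t$, as one sees by treating $t \le L^{-1/2}$ and $t \ge L^{-1/2}$ separately. Continue the path by the segment from $(L_0/L,\beta_{L_0})$ to $(0,0)$. On this segment both $S_{1/L}E(\beta')$ and $S_tz(L)$ are $O(1/L)$. For large $L$ the whole path lies in $\Sigma(\beta_L,L,\delta_0)$, which is a contradiction.

A semialgebraic function which tends to zero does so at a polynomial rate. Hence for some $c \in (0,1]$ and all large $L$ there is a path in $\Sigma(\beta,L,L^{-2c})$. The function defining this set has Lipschitz constant polynomial in $L$ on the region $0 \le t \le 1$, $|\beta'| \le L^e$. Cover the region by polynomially many cubes of side $L^{-e'}$, with $e'$ large. Replace the path by a polygonal path through a chain of distinct adjacent cubes which it meets. The new path has polynomial length and lies in $\Sigma(\beta,L,L^{-c})$.
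\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In this proof the constants implied by $\lsim$ and $O(\cdot)$ depend only on $X$, $Y$ and $f_0$. By Theorem \ref{thm:manin} we may assume that $L$ is a large integer.

Embed $X$ piecewise linearly in some $\RR^N$ with $N \ge 2$. Let $Z$ be a compact polyhedral neighborhood of $X$ with a piecewise linear retraction onto $X$. Using the retraction, extend $f_0$ and the given $L$-Lipschitz map $f$ to $Z$. After a fixed homotopy and a fixed subdivision, we may assume that $f_0$ is simplicial on $Z$. Put $\varphi = f^\ast m$ and $p_0 = f_0^\ast m$. Then $|\varphi(v)| \lsim L^{|v|}$, and the forms $p_0(v)$ are piecewise polynomial. Theorem \ref{thm:manin} gives an $L^{O(1)}$-Lipschitz homotopy $F$ from $f$ to $f_0$.

\medskip
\noindent\emph{Step 1: the largest scale.}
Lemma \ref{lem:normal}(1), with $A$ empty, gives a homotopy $\Phi$ from $\varphi$ to a $D$-map $p$. We have $|\Phi(v)| \lsim L^w$, and the forms $p(v)$ are polynomial of bounded degree. Together, $F^\ast m$ and $\Phi$ give a homotopy from $p_0$ to $p$ of norm $L^{O(1)}$. Apply Lemma \ref{lem:normal}(1) again, now to this homotopy and relative to its ends. We obtain a homotopy $\beta$ from $p_0$ to $p$ with $|\beta| \le L^{O(1)}$. It lies in a fixed finite dimensional vector space $\mathcal{B}$, namely the space of degree-preserving linear maps from $V$ to the piecewise polynomial forms of suitably bounded degree on $Z \times [0,1]$.

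For any $\beta' \in \mathcal{B}$, apply Lemma \ref{lem:correction} to $\beta'$ with initial value $p_0$, and let $E(\beta')$ be the final value of the resulting homotopy. Then $E$ is a polynomial map with $E(0) = p_0$ and $E(\beta) = p$. For each generator $v$, the forms $E(\beta')(v)$ span a finite dimensional space. Let $\mathcal{P}$ be the direct sum of these spaces. We have $|S_{1/L}p| \lsim 1$, so Lemma \ref{lem:path} gives a path $(t(\sigma),\beta(\sigma))$.

Now apply Lemma \ref{lem:correction} to the whole family $\beta(\sigma)$, over the base $Z \times [0,1]$ with coordinates $(x,\sigma)$, again with initial value $p_0$. Its final value is a homotopy $P$ from $p$ to $p_0$. It has norm $L^{O(1)}$, and $P|_\sigma = E(\beta(\sigma))$.

From now on we enlarge $Z$ to $LZ \subset \RR^N$, keeping the same names for all maps and forms. We let $\Phi$ run for time $L$. We let $\sigma$ run over $[0,T]$, where $T = L^{O(1)}$ is so large that $|t'| \le L^{-2}$ and the $d\sigma$-components of $P$ have norm at most $1/L$. The enlargement divides the norm of a $k$-form by $L^k$, so
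\begin{equation}\label{eq:rescaled}
\begin{gathered}
|\varphi(v)| \lsim 1, \qquad |p_0(v)| \lsim L^{-|v|}, \qquad |\Phi(v)| \lsim L^a, \\
|P(v) - t(\sigma)^w p(v)| \lsim L^{a-c}.
\end{gathered}
\end{equation}
Fix $\nu > 0$ so that $Z$ contains the $2\nu$-neighborhood of $X$, and let $U$ be the open $\nu L$-neighborhood of $LX$. The maps of $\RR^N$ used below move points by $o(L)$, so all our pullbacks are defined.

\medskip
\noindent\emph{Step 2: a homotopy concentrated near grids.}
Let $\eta > 0$ be a small constant, to be chosen in Step 3, and let $R_0$ be large in terms of $\eta$ and $N$. Put $R_{j+1} = R_j^{1+\eta}$, and define $J$ by $R_{J+1} \le L < R_{J+2}$. Note that $R_J = o(L)$. For $1 \le j \le J$, let $G_j$ be the grid of mesh $R_j$, and let $W_j$ be its closed $R_{j-1}$-neighborhood. Put $W_0 = \RR^N$ and
\[ \rho(x) = \max\Bigl(1,\ \max_{1 \le j \le J}\bigl(2R_{j-1} - \dist(x,G_j)\bigr)\Bigr). \]
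This function is $1$-Lipschitz, and $\rho \ge R_{j-1}$ on $W_j$.

Consider the continuous function on $\RR$ which equals $(k+\frac12)R_j$ on each interval $[kR_j + R_{j-1},(k+1)R_j - R_{j-1}]$ and is affine between these intervals. Applying it to every coordinate gives a map $\pi_j: \RR^N \rightarrow \RR^N$. This map is $R_j^\eta$-Lipschitz, moves points by $O(R_j)$, and is locally constant outside $W_j$. Put $\pi_0 = \Id$.

We define a homotopy $\Psi$ on $U \times [0,T']$ from $\pi_J^\ast p$ to $\varphi$. First run $(\pi_J \times \Id)^\ast\Phi$ backwards, which takes time $L$ and ends at $\pi_J^\ast\varphi$. Then, for $i = J-1,\ldots,0$, pull back $\varphi$ by the straight-line homotopy from $\pi_{i+1}$ to $\pi_i$, run for time $R_{i+1}$. Generators have degree at least $2$. So on generators the first piece vanishes outside $W_J$, and the piece with index $i$ vanishes outside $W_i \cup W_{i+1}$.

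Given $x \in U$, let $j$ be the largest index with $x \in W_j$. Put $r = R_{j+1}$ if $j < J$, and $r = L$ if $j = J$. Over a neighborhood of $x$, the forms $\Psi(v)$ vanish except during a final interval of length at most $3r$, and
\begin{equation}\label{eq:Psi}
|\Psi(v)| \lsim r^{a + \eta|v|}.
\end{equation}

\medskip
\noindent\emph{Step 3: contracting.}
On $(U \times [0,T]) \times [0,T']$ define $\Theta(v) = t(\sigma)^w\Psi(v)$. Apply Lemma \ref{lem:correction} with the differential $D$ and the initial value $(\pi_J \times \Id)^\ast P$. Let $\Xi = \widetilde\Theta|_{T'}$, a $D$-map on $U \times [0,T]$.

At $\sigma = 0$ we have $\Theta = \Psi$, which needs no correction. At $\sigma = T$, $\Theta$ vanishes on $V$. So $\Xi$ is a homotopy from $\varphi$ to $\pi_J^\ast p_0$. We claim that
\begin{equation}\label{eq:Xi}
|\Xi(v)| \lsim \rho^{a}.
\end{equation}

Work near a point $x$, with $j$ and $r$ as in Step 2. Below, the constants implied by $O(\eta)$ do not depend on $\eta$. We have
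\[ d\Theta(v) - \Theta(Dv) = wt^{w-1}t'\,d\sigma \wedge \Psi(v) + \sum_{i \ge 1}(t^w - t^{w-i})\Psi(d_iv). \]
Here $|t'| \le r^{-2}$, and $d_iv$ has depth at most $a-2$. By (\ref{eq:Psi}), the right side has norm $\lsim r^{a-2+O(\eta)}$.

If $j < J$, the initial value vanishes on generators near $x$. So does $\widetilde\Theta$ before the final interval, and we may restrict attention to that interval. If $j = J$, then by (\ref{eq:rescaled}) the initial value differs from $\Theta|_0$ on $v$ by $\lsim r^{a-c+O(\eta)}$. In both cases Lemma \ref{lem:correction}(2) applies, with $3r$ in place of $r$, with $\theta = r^{-c}$, and with $M \lsim r^{O(\eta)}$. Thus
\[ |\Xi(v) - t^w\varphi(v)| \lsim r^{a-c+C_0\eta}, \]
where $C_0$ is independent of $\eta$.

If $j = 0$ then $r$ is a constant. If $j \ge 1$ then $r \le R_{j+2} \le \rho(x)^{(1+\eta)^3}$. Choose $\eta < 1$ so small that $(1+\eta)^3(a - c + C_0\eta) \le a$ for each of the finitely many depths $a$. This proves (\ref{eq:Xi}).

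\medskip
\noindent\emph{Step 4: making the forms bounded.}
We may assume $\gamma \le 1$ in Theorem \ref{thm:construction}. Put $\epsilon = \eta\gamma$.

Extend $\Xi$ to $U \times \RR$ by constant homotopies. Its ends $\varphi$ and $\pi_J^\ast p_0$ are bounded by (\ref{eq:rescaled}). So (\ref{eq:Xi}) still holds when $\rho$ is replaced by the $2$-Lipschitz function
\[ (x,\sigma) \mapsto \max\bigl(1,\ \rho(x) - \dist(\sigma,[0,T])\bigr). \]
Apply Theorem \ref{thm:realization} in $\RR^{N+1}$. Since $\rho = o(L)$, we obtain a homotopy $\Xi'$ from $\varphi$ to $\pi_J^\ast p_0$ with $|\Xi'(v)| \lsim \rho^\epsilon$. It is defined over the $\nu L/2$-neighborhood of $LX$, for $-L \le \sigma \le T+L$.

For $1 \le j \le J$, take the map of Theorem \ref{thm:construction} with $K = R_j/(4R_{j-1})$, and conjugate it by the dilation of ratio $4R_{j-1}$. Call the result $\psi_j$. It moves points by at most $R_j$ and is $(1+O(R_{j-1}^{-\epsilon}))$-Lipschitz. Its derivative is $O(R_{j-1}^{-\epsilon})$ on the preimage of the $4R_{j-1}$-neighborhood of $G_j$. Put
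\[ \psi = \psi_1 \circ \psi_2 \circ \cdots \circ \psi_J. \]
The product of the Lipschitz constants of the $\psi_j$ is bounded independently of $J$. We claim that
\begin{equation}\label{eq:psi}
\|d\psi_x\| \lsim \rho(\psi(x))^{-\epsilon}.
\end{equation}
This is clear if $\rho(\psi(x)) = 1$. Otherwise there is an index $j$ with $\rho(\psi(x)) \le 2R_{j-1}$ and $\dist(\psi(x),G_j) < 2R_{j-1}$. The map $\psi_1 \circ \cdots \circ \psi_{j-1}$ moves points by at most $2R_{j-1}$. Hence $\psi_j \circ \cdots \circ \psi_J(x)$ is within $4R_{j-1}$ of $G_j$, and the chain rule gives (\ref{eq:psi}).

By (\ref{eq:psi}), the pullback of $\Xi'$ under $(x,\sigma) \mapsto (\psi(x),\sigma/L)$ has norm $O(1)$ on generators. It runs from $\psi^\ast\varphi$ to $(\pi_J\psi)^\ast p_0$. Join these ends to $\varphi$ and $p_0$ using the straight-line homotopies from $\psi$ and $\pi_J\psi$ to the identity, each run for time $L$. These two homotopies of maps are $O(1)$-Lipschitz and $O(L^\eta)$-Lipschitz respectively, so the pulled-back forms are bounded by (\ref{eq:rescaled}). Restricting to $LX$, we have a homotopy $\Xi''$ from $f^\ast m$ to $f_0^\ast m$ which has norm $O(1)$ on generators and runs for time $L^{O(1)}$.

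\medskip
\noindent\emph{Step 5: returning to maps.}
The homotopy $\Xi''$ need not be homotopic to $F^\ast m$ relative to its ends. Their difference, which is $\Xi''$ reversed followed by $F^\ast m$, is a homotopy from $p_0$ to itself. Viewed on $X \times [0,1]$, it has norm $L^{O(1)}$. By Lemma \ref{lem:normal}(2), it is homotopic relative to its ends to a homotopy of the form $p_0 + d\sigma \wedge \alpha$ with $|\alpha(v)| \le L^{O(1)}$. If we run this for a sufficiently long polynomial time, it has norm $O(1)$.

Append it to $\Xi''$. The result is a $D$-map on $LX \times [0,T_1]$, with $T_1 = L^{O(1)}$. It has norm $O(1)$ on generators, and it is homotopic to $F^\ast m$ relative to the ends. Precompose with a quasi-isomorphism $\mathcal{M} \rightarrow (\Lambda V,D)$ from a minimal algebra and apply Theorem \ref{thm:shadow}. We obtain an $O(1)$-Lipschitz homotopy $LX \times [0,T_1] \rightarrow Y$ from $f$ to $f_0$. On $X \times [0,1]$ it has thickness $O(L)$ and length $O(T_1)$.
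\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spheres}]
Fix base points. Since $Y$ is compact and simply connected, loops of bounded length contract through loops of bounded length. Given any path $y(t)$ in $Y$, we can therefore find, by subdividing it finely, a continuous family of uniformly Lipschitz paths from the base point to $y(t)$. We can arrange that the first and last of them are prescribed shortest paths. Inserting these paths on a collar turns free maps and homotopies of thickness $O(L)$ into based ones of thickness $O(L)$.

We may thus assume that the two maps $f$ and $g$ are based. Let $\bar g$ be $g$ composed with a reflection. By Theorem \ref{thm:main}, $f + \bar g$ has a based null-homotopy of thickness $O(L)$. The standard null-homotopy of $\bar g + g$ also has thickness $O(L)$. Hence so does $f \simeq f + (\bar g + g) \simeq (f + \bar g) + g \simeq g$.\end{proof}

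\section{Proof of Theorem \ref{thm:construction}}\label{sec:construction}

We first treat a family of parallel lines in the plane. The preimage of a thin strip around each line will be a thin strip around a steep sine curve. Every horizontal line spends only a small part of its length in that strip, so we can afford to hold the first coordinate nearly constant there. We then compose such maps in all the coordinate planes.

\begin{lemma}\label{lem:plane}
Let $A$ be large, $\ell > 0$ and $K \ge A^6\ell$. There is a smooth map $\xi = (\xi^1,\xi^2): \RR^2 \rightarrow \RR^2$ with the following properties.
\begin{enumerate}
\item $\xi$ moves points by at most $A^6\ell$.
\item At each point, $d\xi$ is within $O(1/A)$ of a diagonal matrix with entries in $[0,1]$.
\item $d\xi = O(1/A)$ wherever $\dist(\xi^2,K\ZZ) \le \ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
After rescaling we may assume that $\ell = A^{-3}$, so that $K \ge A^3$. Fix a smooth function $\chi: \RR \rightarrow [0,1]$ which equals $1$ on $[-1,1]$ and is supported in $(-2,2)$. For $|y| \le K/2$ let $\mu(x,y) = \chi(y - A^2\sin x)$, and let $\bar\mu(y)$ be its mean in $x$. For each $y$, the set of $x \in [0,2\pi]$ with $|y - A^2\sin x| \le 2$ has measure $O(1/A)$. So the integrals of $\mu$ and of $|\partial_y\mu|$ over a period are $O(1/A)$. Define
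\[ \xi^1(x,y) = \frac{1}{1 - \bar\mu(y)}\int_0^x \bigl(1 - \mu(x',y)\bigr)\,dx'. \]
The function $\xi^1 - x$ is $2\pi$-periodic in $x$. It vanishes for $|y| \ge A^2+2$, and we extend it $K$-periodically in $y$. It follows that $\xi^1 - x$ and $\partial_y\xi^1$ are $O(1/A)$, and that $0 \le \partial_x\xi^1 \le 1 + O(1/A)$. Moreover $\partial_x\xi^1 = 0$ where $|y - A^2\sin x| \le 1$.

Choose a smooth, odd, increasing function $h$ with $h(y+K) = h(y)+K$ and with $h(y) = A^{-3}y$ for $|y| \le 2A^2$. Since $K \ge A^3$, we can arrange that $h' \le 1 + O(1/A)$ and $h(y) - y = O(A^2)$. Define
\[ \xi^2(x,y) = h(y) - A^{-1}\sin x. \]
Properties (1) and (2) follow.

For (3), by periodicity we may assume that $|\xi^2| \le A^{-3}$. Then $|h(y)| < 2A^{-1}$, so $|y| < 2A^2$. Therefore $h'(y) = A^{-3}$ and $|y - A^2\sin x| = A^3|\xi^2| \le 1$. All four entries of $d\xi$ are then $O(1/A)$.
\end{proof}

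\begin{proof}[Proof of Theorem \ref{thm:construction}]
Let $n = N(N-1)$ and $A = K^{1/(7n)}$. List the ordered pairs of distinct coordinates as $(i_1,k_1),\ldots,(i_n,k_n)$. Let $\xi_j$ act on the coordinates $(x_{i_j},x_{k_j})$ by the map of Lemma \ref{lem:plane} with $\ell = \ell_j = A^{7(j-1)}$, and let it fix the other coordinates. Put $\psi = \xi_1 \circ \cdots \circ \xi_n$. This map is $(1+O(1/A))$-Lipschitz, and it moves points by at most $2A^{7n-1} \le K$.

Suppose that the $k$-th coordinate of $\psi(x)$ is within $1$ of $K\ZZ$. Since $1 + \sum_{i<j}A^6\ell_i \le \ell_j$, the $k$-th coordinate of $\xi_j \circ \cdots \circ \xi_n(x)$ is within $\ell_j$ of $K\ZZ$, for every $j$. So property (3) applies to each factor with $k_j = k$. Up to an error $O(1/A)$, the matrix $d\psi_x$ is thus a product of diagonal matrices, and each diagonal entry vanishes in at least one of them. Hence $d\psi_x = O(1/A)$. The theorem holds with $\gamma = 1/(8n)$.
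\end{proof}

\section{Proof of Theorem \ref{thm:realization}}\label{sec:realization}

At a large scale, a $D$-map looks like a $D_s$-map with $s$ small. On a cube it is therefore close to a $D_0$-map. The algebra $(\Lambda V,D_0)$ is the model of a space with efficient self-maps, and we use these to reduce the scale by a large factor $q$ at a cost of only $q^\epsilon$. Theorem \ref{thm:construction} absorbs the cost of patching the cubes together. We then iterate.

The minimal algebra $(\Lambda V,D_0)$ has finite dimensional cohomology. It is therefore the minimal model of a finite simply connected CW complex $Y_0$ whose cellular differential is zero \cite[\S9]{FHT}. Attaching the cells through simplicial mapping cylinders, we may take $Y_0$ to be a polyhedron with a filtration
\[ \{\textup{point}\} = Y^1 \subset Y_-^2 \subset Y^2 \subset Y_-^3 \subset Y^3 \subset \cdots. \]
Here $Y_-^k$ deformation retracts onto $Y^{k-1}$, and $Y^k$ is obtained from $Y_-^k$ by gluing in unit $k$-cubes along embedded spheres, one for each $k$-cell. Let $m_0: (\Lambda V,D_0) \rightarrow \Omega^\ast(Y_0)$ be the model.

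\begin{lemma}\label{lem:formal}
For every $\epsilon > 0$ there are arbitrarily large $q$ such that $m_0$ is homotopic to a $D_0$-map $m_q$ with $|m_q(v)| \le q^{\epsilon - a}$.
\end{lemma}

\begin{proof}
The weights $w(v)$ are positive and are preserved by $D_0$. For a finite simply connected complex with such a grading, the automorphism $v \mapsto q_0^{w(v)}v$ is induced by a self-map for all nonzero multiples $q_0$ of some positive integer \cite{M2}. Fix such a $q_0$, and let $h: Y_0 \rightarrow Y_0$ satisfy $h^\ast m_0 \simeq S_{q_0}m_0$. Since the cohomology lies in depth zero, $h$ multiplies $H_k(Y_0) = H_k(Y^k,Y_-^k)$ by $q_0^k$.

By induction on $k$, we homotope $h$ to a piecewise linear map of the following form. It sends $Y_-^k$ into $Y^{k-1}$. Each unit $k$-cube contains $q_0^k$ disjoint cubes of side $1/(2q_0)$ which are mapped onto it by homotheties, and the rest of the unit cube is sent into $Y_-^k$. The first condition is arranged using the deformation retraction. The second is arranged using the Hurewicz isomorphism $\pi_k(Y^k,Y_-^k) \cong H_k(Y^k,Y_-^k)$.

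Along an orbit of $h$, the stage of the filtration drops at most $2\dim Y_0$ times. Every other step is given by one of the homotheties, unless the orbit has reached the base point. Hence $\Lip(h^j) \le C(q_0)(2q_0)^j$.

For $q = q_0^j$ put $m_q = S_{1/q}(h^j)^\ast m_0$. This is homotopic to $m_0$, and $|m_q(v)| \le C'(q_0)\,2^{j|v|}q^{-a}$. The lemma follows by taking first $q_0$ and then $j$ large.
\end{proof}

\begin{lemma}\label{lem:cube}
Fix $N$ and $\epsilon > 0$. There are arbitrarily large $q$, each with a constant $B \ge 1$, such that for every positive integer $K$ there is $s_0 > 0$ with the following property. Let $s \le s_0$, and let $\varphi$ be a $D_s$-map on $Q = [0,K]^N$ with $|\varphi(v)| \le 1$. Then there is a homotopy $\Phi$ of $D_s$-maps on $Q \times [0,1]$, starting at $\varphi$, with
\[ |\Phi(v)| \le B \quad \text{and} \quad \bigl|\Phi(v)|_1\bigr| \le q^{\epsilon - a}. \]
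\end{lemma}

\begin{proof}
Pull back $\varphi$ by the map $(x,\tau) \mapsto \tau x$. Apply Lemma \ref{lem:correction} to the result, using the differential $D_0$ and the initial value which is zero on $V$. The final value is a null-homotopic $D_0$-map $\varphi_0$ with $|\varphi_0(v) - \varphi(v)| \le C(K)s$. For small $s$ we have $|\varphi_0(v)| \le 2$.

By Theorem \ref{thm:shadow}, there is a $C$-Lipschitz map $g: Q \rightarrow Y_0$ and a homotopy of norm at most $C$ from $\varphi_0$ to $g^\ast m_0$. Here $C$ is independent of $K$. Take $m_q$ from Lemma \ref{lem:formal} with $\epsilon/2$ in place of $\epsilon$, and append the pullback by $g$ of a fixed homotopy from $m_0$ to $m_q$. This gives a homotopy $\Theta$ of $D_0$-maps on $Q \times [0,1]$, whose norm is at most a constant $B-1$ depending on $q$ but not on $K$. When $q$ is large, its final value satisfies $|g^\ast m_q(v)| \le \frac12 q^{\epsilon-a}$.

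Apply Lemma \ref{lem:correction} to $\Theta$, now using the differential $D_s$ and the initial value $\varphi$. The resulting homotopy $\Phi$ is within $C(K,q)s$ of $\Theta$, so it has the required properties when $s$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realization}]
Only finitely many weights occur. So it suffices to prove the bound $|\varphi'(v)| \le C\rho^{\epsilon w}$ for each $\epsilon \in (0,1)$.

Say that a $D$-map has \emph{size $(\lambda,r)$} if its value on each generator has norm at most $\lambda^w r^a$. We allow $\lambda$ and $r$ to be functions. Since $a \le w$, size $(\lambda,kr)$ implies size $(k\lambda,r)$ for $k \ge 1$.

Let $C_1 \ge 1$ be a sufficiently large constant depending only on $N$ and $Y$. We make the following choices, in order.
\begin{enumerate}
\item Take $q \ge 4$ and $B$ from Lemma \ref{lem:cube}, with $q^\epsilon \ge C_1$.
\item Take an integer $K \ge 2\max(K_0,1)$ with $C_1B(K/2)^{-\gamma} \le q^{-a}$ for all the depths $a$ that occur. Let $s_0 \le 1$ be given by Lemma \ref{lem:cube}.
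\item Let $H(u) = 1$ for $u \le 1$, let $H(u) = C_1Bq\,u^\epsilon$ for $u \ge 2$, and let $H$ be affine on $[1,2]$. Then $\log H$ is Lipschitz, and
\begin{equation}\label{eq:H}
H(u) \ge u \ \text{ for } u \le q, \qquad H(qu) \ge q^\epsilon H(u) \ \text{ for } u \ge 1.
\end{equation}
\item Take $0 < \kappa \le \min(s_0,1/2)$ small in terms of $N$, $K$ and $H$.
\end{enumerate}
Put $r_j = q^j$ and $u_j = \kappa\rho/r_j$, and let $\lambda_j = (b/\kappa)H(u_j)$. Note that $\varphi$ has size $(b/\kappa,\kappa\rho)$.

By downward induction on $j \ge 0$, we construct $D$-maps $\varphi_j$ which have size $(\lambda_j,r_j)$ and agree with $\varphi$ where $u_j < 1$. The passage from $j$ to $j-1$ removes a boundary layer of width $O(Kr_j)$ from the domain. We begin with $\varphi_j = \varphi$ for the least $j$ with $r_j \ge R$. The total width removed is then at most $CR$, and $\varphi' = \varphi_0$ proves the theorem.

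Suppose that $\varphi_j$ is given, with $j \ge 1$, and write $r$, $u$, $\lambda$ for $r_j$, $u_j$, $\lambda_j$. The function $u$ is $(2\kappa/r)$-Lipschitz. By the choice of $\kappa$, the function $\lambda$ varies by a factor of at most $2$ on each ball of radius $10NKr$.

Divide $\RR^N$ into cubes using the grid $G$ of mesh $Kr$. Let $Q$ be one of these cubes contained in the domain, and put $\lambda_Q = \sup_Q\lambda$. Pull $\varphi_j$ back to $[0,K]^N$ by a homothety and apply $S_s$, where $s = 1/(\lambda_Qr) \le s_0$. This gives a $D_s$-map of norm at most $1$ on generators. Apply Lemma \ref{lem:cube} and undo the rescaling. We obtain a homotopy $\Phi_Q$ of $D$-maps on $Q \times [0,r]$, starting at $\varphi_j$, with
\[ |\Phi_Q(v)| \le B\lambda_Q^w r^a, \qquad \bigl|\Phi_Q(v)|_r\bigr| \le q^\epsilon\lambda_Q^w(r/q)^a. \]

Let $\chi: \RR^N \rightarrow [0,1]$ be a $(2/r)$-Lipschitz function which vanishes near $G$ and equals $1$ at distance at least $r$ from $G$. The pullbacks of the $\Phi_Q$ under $(x,\tau) \mapsto (x,\chi(x)\tau)$ are constant homotopies near $G$. They therefore fit together into a single homotopy $\Phi$ starting at $\varphi_j$.

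By Theorem \ref{thm:construction}, rescaled by $2r$, there is a $2$-Lipschitz map $\psi$ which moves points by at most $Kr$ and satisfies $\|d\psi_x\| \le (K/2)^{-\gamma}$ whenever $\dist(\psi(x),G) \le 2r$. Put $\xi = \min(1,\max(0,2u-1))$, and define
\[ \Gamma(x) = \bigl(x + \xi(x)(\psi(x) - x),\ r\xi(x)\bigr), \qquad \varphi_{j-1} = \Gamma^\ast\Phi. \]
The function $\xi$ is $(4\kappa/r)$-Lipschitz, so $\Gamma$ is $3$-Lipschitz by the choice of $\kappa$. Consequently
\begin{equation}\label{eq:crude}
|\varphi_{j-1}(v)| \le C_1B\lambda^w r^a
\end{equation}
everywhere. We must show that $\varphi_{j-1}$ has size $(\lambda_{j-1},r/q)$, where $\lambda_{j-1} = (b/\kappa)H(qu)$. There are three regions to consider.

Where $u < 1/2$, we have $\varphi_{j-1} = \varphi_j = \varphi$. This region contains the set where $u_{j-1} < 1$, as the induction requires. Since $\kappa\rho = (qu)(r/q)$, the $D$-map $\varphi$ has size $((b/\kappa)\max(1,qu),r/q)$. This suffices by the first inequality in (\ref{eq:H}).

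Where $1/2 \le u \le 1$, we have $\lambda = b/\kappa$. So (\ref{eq:crude}) gives size $(C_1Bq\,b/\kappa,r/q)$. This suffices because $qu \ge 2$.

Where $u > 1$, we have $\varphi_{j-1} = \psi^\ast(\Phi|_r)$. If $\dist(\psi(x),G) > r$, the bound on $\Phi_Q|_r$ gives
\[ |\varphi_{j-1}(v)| \le C_1q^\epsilon\lambda^w(r/q)^a \le (q^\epsilon\lambda)^w(r/q)^a \]
near $x$, since $w \ge 2$. Otherwise $d\psi$ is small near $x$, and there
\[ |\varphi_{j-1}(v)| \le C_1B(K/2)^{-\gamma}\lambda^w r^a \le \lambda^w(r/q)^a. \]
In both cases $\varphi_{j-1}$ has size $(q^\epsilon\lambda,r/q)$. This suffices by the second inequality in (\ref{eq:H}), and the induction is complete.
\end{proof}

\end{document}
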